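\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\tM{\widetilde{M}}
\newcommand\tG{\widetilde{\Gamma}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Int}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main*}{Main results}

\title[Multiplicity of twisted ground states]{The maximal multiplicity of twisted ground states on closed surfaces}
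\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest possible multiplicity of the lowest eigenvalue of a Schr\"odinger operator on a non-trivial real line bundle over a closed orientable surface. These are the magnetic operators with zero field and half-integer fluxes. The answer is $2g+1$ in every genus $g\ge 2$, and $4$ on the torus. The construction of the extremal examples also applies to ordinary Schr\"odinger operators: in genus $g$, the $k$-th eigenvalue can have multiplicity $k+2g+1$ as soon as $k\ge g$.
\end{abstract}

\maketitle

\section{Introduction}

It was discovered by Cheng \cite{Cheng} that the topology of a surface limits the multiplicities in its spectrum. Let $\lambda_0\le\lambda_1\le\cdots$ be the eigenvalues of an operator $-\Delta+V$ on a closed orientable surface of genus $g$. Besson \cite{Besson} proved that $\lambda_k$ has multiplicity at most $2k+4g+1$, whatever the metric and the potential, and Nadirashvili \cite{Nad} lowered this to $2k+4g-1$ for $g\ge2$. For $k=1$ and $g\ge 2$, S\'evennec \cite{Sev} obtained the bound $2g+3$.

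Exact values are much harder to come by. On the sphere, Chen, Long and Zhang \cite{CLZ} recently showed that the maximum is $k+1$ for all $k\ge2$. The dependence on the genus is less well understood. For $\lambda_1$, Colin de Verdi\`ere \cite{CdV87} constructed examples with multiplicity of order $\sqrt g$. The formula he conjectured fails in genus $10$ and $17$ \cite{FGPP}. On the other hand, Letrouit and Machado \cite{LM} proved a bound sublinear in $g$ for Laplacians of pinched negative curvature, so in that class the linear bounds coming from nodal topology have the wrong order.

In the presence of a magnetic potential, the question arises already for $\lambda_0$. If the field is arbitrary, there is no topological bound \cite{CT,BCC}. Suppose instead that the field vanishes and all circulations are multiples of $\pi$. The operator is then the complexification of a Schr\"odinger operator on a real line bundle, and its ground states have nodal lines. Helffer, M.~and T.~Hoffmann-Ostenhof and Owen \cite{HHOO} used these lines to bound the multiplicity of $\lambda_0$ on a plane domain linearly in the number of holes. On a closed surface of genus $g$, the classical count of vanishing orders gives the bound $4g+1$. To our knowledge, even the order of growth of the true maximum was unknown.

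\medskip

In this paper we find this maximum in every genus. Our results can be summarized as follows; the full statements are in Section~\ref{sec:setting}.

\begin{main*}
Let $M$ be a closed orientable surface of genus $g\ge2$.
\begin{enumerate}[\rm 1.]
\item On any non-trivial real line bundle over $M$, the maximal multiplicity of the lowest eigenvalue of a Schr\"odinger operator is exactly $2g+1$.
\item For every $k\ge g$, there is a Schr\"odinger operator acting on functions on $M$ whose eigenvalue $\lambda_k$ has multiplicity $k+2g+1$.
\end{enumerate}
\end{main*}

Thus for twisted ground states, nodal topology gives the exact answer, and the growth in $g$ is linear. The second result shows that each handle adds at least $2$ to the value $k+1$ of \cite{CLZ}, and that Nadirashvili's bound is within a factor $2$ of the truth throughout the range $k\ge g$. It is only a lower bound: we do not prove that $k+2g+1$ is optimal. Our examples also use the potential, and we claim no lower bound for pure Laplacians.

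The upper bound follows the strategy introduced by S\'evennec \cite{Sev}. One cuts the unit sphere of the eigenspace into pieces according to the Euler characteristic of nodal domains, and applies the Borsuk--Ulam theorem. Here there are at most $2g$ pieces, and we show that each of them costs one dimension, except the last, which costs two.

Most of the work lies in the examples. We attach small tori to a sphere. Seen from the sphere, the zero modes of a small torus look like multipoles. Different multipoles normally interact, and this destroys the degeneracy. The key observation is that the interaction vanishes, for multipoles of all orders, if they are placed on the real axis and have the form
\[
\Re\big(\ee^{\ii\pi/4}(z-x_j)^{-a}\big).
\]
The products of these functions are moreover linearly independent. The remaining errors can therefore be removed by a small potential, as in Colin de Verdi\`ere's use of Arnold's transversality hypothesis \cite{CdV88}. The examples of \cite{CLZ} on the sphere rely on transversality too, but start from a matrix on a planar graph.

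Section~\ref{sec:setting} contains the definitions and the statements. The upper bound is proved in Section~\ref{sec:upper}. In Section~\ref{sec:glue} we prove a gluing theorem for certain pointed surfaces, which we call blocks, and in Section~\ref{sec:blocks} we explain how to produce blocks. Section~\ref{sec:examples} gives four examples, from which the lower bounds follow. Sections~\ref{sec:glue}--\ref{sec:examples} can be read independently of Section~\ref{sec:upper}.

\section{Schr\"odinger operators on real line bundles}\label{sec:setting}

\subsection{Definitions and statements}
All surfaces are connected, and all metrics and potentials are smooth and real. Let $M$ be a closed Riemannian surface and $L$ a Euclidean line bundle over $M$. The transition functions of $L$ are $\pm1$, so $H=-\Delta+V$ acts on its sections. The quadratic form of $H$ is
\[
Q(f)=\int_M|\dd f|^2\,\dd A+\int_M f^2\,V\dd A\,,\qquad f\in H^1(M;L)\,.
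\]
We write $Q(f,f')$ for the associated bilinear form. The \emph{index} $\ind Q$ is the number of negative eigenvalues of $H$, and the \emph{nullity} is $\dim\ker Q=\dim\ker H$. The form $Q$ depends only on the conformal class and on the measure $V\dd A$, so it suffices to specify these two objects.

\begin{definition}
We denote by $m_k(M,L)$ the largest multiplicity of $\lambda_k(H)$, over all metrics and potentials on $M$.
\end{definition}

\begin{theorem}\label{th:ground}
Let $M$ be orientable of genus $g\ge1$ and let $L$ be non-trivial. Then $m_0(M,L)=2g+1$ if $g\ge2$, and $m_0(M,L)=4$ if $g=1$.
\end{theorem}

\begin{theorem}\label{th:higher}
Assume one of the following:
\begin{enumerate}[\rm (i)]
\item $M$ is orientable, $L$ is non-trivial and $k\ge0$;
\item $M$ is orientable of genus $g$, $L$ is trivial and $k\ge\max(g,1)$;
\item $M$ is a connected sum of $h\ge1$ projective planes, $L$ is trivial and $k>h/2$.
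\end{enumerate}
Then some Schr\"odinger operator on $L$ has index $k$ and nullity $k+3-\chi(M)$. In particular,
\[
m_k(M,L)\ge k+3-\chi(M)\,.
\]
\end{theorem}

\subsection{Finite-dimensional reduction}\label{sec:reduction}
We will use the following standard facts twice. Let $Q$ be a bounded symmetric form on a Hilbert space $Z\oplus X$, where $Z$ is finite-dimensional and $X$ is closed. Assume $Q|_X$ is invertible, meaning that it induces an isomorphism $X\to X^*$. For $u\in Z$, let $Ru$ be the unique element of $u+X$ which is $Q$-orthogonal to $X$. The \emph{reduced form} on $Z$ is $\cM(u)=Q(Ru)$. Since the sum $RZ\oplus X$ is $Q$-orthogonal,
\begin{equation}\label{e:schur}
\ind Q=\ind (Q|_X)+\ind\cM\,,\qquad \ker Q=R(\ker\cM)\,.
\end{equation}
Both $R$ and $\cM$ depend smoothly on $Q$. If $Z=\ker Q$, the derivative of $\cM$ at $Q$ in a direction $Q'$ is $Q'|_Z$. We denote by $\Sym(Z)$ the space of symmetric forms on $Z$.

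We will prescribe $\cM$ using Brouwer's theorem in this form: if $\Phi$ is continuous on a ball $\{|s|\le r\}$ of a Euclidean space and satisfies $|\Phi(s)-s|\le r$ there, then $\Phi$ has a zero.

\section{The upper bound}\label{sec:upper}

In this section $M$ is orientable of genus $g\ge1$ and $L$ is non-trivial. Let $\tM\to M$ be the connected double cover defined by $L$, and $\tau$ its deck transformation. Sections of $L$ are functions on $\tM$ with $u\circ\tau=-u$. Let $E$ be the eigenspace of $\lambda_0$ and $\mathbb S$ its unit sphere. For $u\in\mathbb S$, put
\[
\Omega(u)=\{u>0\}\subset\tM\,,\qquad \chi(u)=\chi(\Omega(u))\,.
\]
Note that $\Omega(-u)=\tau\Omega(u)$, and that $\Omega(u)$ projects injectively to $M$.

\subsection{The nodal domain of a ground state}
By the local structure theorem for eigenfunctions \cite{Cheng}, the set $u^{-1}(0)$ is a finite graph, possibly with circle components, whose vertices have even degree at least $4$. The function $u$ changes sign across each edge. Let $T$ be a thin $\tau$-invariant closed regular neighbourhood of this graph. We call $K=\Omega(u)\setminus\Int T$ a \emph{core} of $\Omega(u)$. It is a compact surface with non-empty boundary and a deformation retract of $\Omega(u)$. Any compact subset of $\Omega(u)$ lies in the interior of some core.

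\begin{lemma}\label{lem:core}
The surfaces $K$ and $\tM\setminus\Int K$ are connected, the map $\pi_1(K)\to\pi_1(\tM)$ is injective, and $2-2g\le\chi(u)\le1$.
\end{lemma}

\begin{proof}
We argue as in \cite{HHOO} for the first point. If $D$ is a component of $\Omega(u)$, then $u\mathbf 1_{D\cup\tau D}$ is a section with Rayleigh quotient $\lambda_0$, hence an eigenfunction. By unique continuation it cannot vanish on an open set, so $D=\Omega(u)$. Thus $K$ is connected. Each component of $T$ meets $\tau K$, so $\tM\setminus\Int K=T\cup\tau K$ is connected as well.

Suppose a boundary circle of $K$ is null-homotopic. Then it bounds a disc, which by the above is either $K$ or $\tM\setminus\Int K$. In the second case $K$ would have positive genus and $\tau K$ would be planar, which is absurd. So either $K$ is a disc or all its boundary circles are essential. In both cases $\pi_1(K)$ injects.

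Finally, $2(2-2g)=\chi(\tM)=2\chi(K)+\chi(T)$, and $\chi(T)\le0$.
\end{proof}

Let $[G(u)]$ be the conjugacy class of the subgroup $\pi_1(\Omega(u))$ of $\pi_1(\tM)$, and let
\[
X_j=\{u\in\mathbb S:\chi(u)=j\}\,,\qquad 2-2g\le j\le1\,.
\]
These $2g$ sets are invariant under $u\mapsto-u$ and cover $\mathbb S$.

\begin{lemma}\label{lem:semi}
The function $\chi$ is upper semicontinuous on $\mathbb S$, and $[G(u)]$ is locally constant on each $X_j$.
\end{lemma}

\begin{proof}
Let $K$ be a core of $\Omega(u)$. If $u'$ is close to $u$, then $u'>0$ on $K$, so $K\subset\Int K'$ for some core $K'$ of $\Omega(u')$. Let $C$ be a component of $K'\setminus\Int K$. It has a boundary circle in $\partial K$, because $K'$ is connected. It also has one in $\partial K'$. Otherwise $C$ would be the whole of the connected set $\tM\setminus\Int K$, whereas $u'<0$ on $\tau K$. Hence $\chi(C)\le0$, with equality only if $C$ is an annulus joining $\partial K$ to $\partial K'$. It follows that $\chi(u')\le\chi(u)$, and that $K$ is a deformation retract of $K'$ in case of equality.
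\end{proof}

\subsection{Odd maps on the strata}

\begin{lemma}\label{lem:sign}
If $g\ge2$ and $j\le0$, there is a continuous odd map $X_j\to\{\pm1\}$.
\end{lemma}

\begin{proof}
It suffices to show that $[G(u)]\ne[G(-u)]$ for $u\in X_j$. Indeed, we may then fix a total order on the conjugacy classes and define the sign by comparing these two. This sign is locally constant by Lemma~\ref{lem:semi}.

Using an auxiliary hyperbolic metric, write $M=\Gamma\backslash\HH^2$ and $\tM=\tG\backslash\HH^2$, and lift $u$ to $\HH^2$. The elements of $\Gamma\setminus\tG$ change the sign of $u$. By Lemma~\ref{lem:core}, $\Gamma$ acts transitively on the nodal domains in $\HH^2$. Let $U$ be a positive one. Its stabilizer $G$ is contained in $\tG$, represents $[G(u)]$, and is free of rank $1-j$. Suppose $[G(u)]=[G(-u)]$. Then some negative domain $\gamma U$, with $\gamma\notin\tG$, also has stabilizer $G$.

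If $j<0$, then $G$ is non-elementary, so it contains elements $\gamma_1,\gamma_2$ whose axes cross. There is a $\gamma_1$-periodic curve in $U$ and a $\gamma_2$-periodic curve in $\gamma U$. They stay at bounded distance from the respective axes, so they intersect. This is a contradiction.

If $j=0$, then $\Omega(u)$ is an annulus which embeds in $M$. So $G$ is generated by the class of an essential simple closed curve of $M$, and is a maximal cyclic subgroup of $\Gamma$. Such a subgroup is its own normalizer. But $\gamma$ normalizes $G$ and $\gamma\notin G$, again a contradiction.
\end{proof}

The holonomy of $L$ has the form $(-1)^{\nu}$ for some homomorphism $\nu:H_1(M;\Z)\to\Z$, since this group is free abelian. Given such a $\nu$, choose a closed one-form $\eta$ with periods $\nu$. Then $\phi_\nu=\exp(\ii\pi\int\eta)$ is a map $\tM\to S^1$ with $\phi_\nu\circ\tau=-\phi_\nu$.

\begin{lemma}\label{lem:circle}
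Let $X\subset\mathbb S$ be symmetric. Assume that for each $u\in X$ there is a continuous $\theta_u:\Omega(u)\to\R$ with $\ee^{\ii\theta_u}=\phi_\nu$. Then there is a continuous odd map $X\to S^1$. In particular, this holds for $X=X_1$.
\end{lemma}

\begin{proof}
By compactness, there are a finite $\tau$-invariant set $A\subset\tM$ and $\delta>0$ such that $\max_Au>\delta$ for all $u\in\mathbb S$. Define
\[
\Phi(u)=\exp\bigg(\ii\,\frac{\sum_{x\in A}(u(x)-\delta)_+\,\theta_u(x)}{\sum_{x\in A}(u(x)-\delta)_+}\bigg).
\]
As $\Omega(u)$ is connected, $\theta_u$ is unique up to a constant in $2\pi\Z$, so $\Phi$ is well defined. It is odd because we may take $\theta_{-u}\circ\tau=\theta_u+\pi$.

For $u'$ near $u$, only points of $A\cap\Omega(u)$ contribute to $\Phi(u')$. Join these points by paths in $\Omega(u)$. The paths remain in $\Omega(u')$, so we may choose $\theta_{u'}=\theta_u$ on $A\cap\Omega(u)$. This proves continuity. The last claim holds because $\Omega(u)$ is a disc when $u\in X_1$.
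\end{proof}

\subsection{End of the proof of the upper bound}

\begin{proposition}\label{prop:upper}
We have $\dim E\le2g+1$ if $g\ge2$, and $\dim E\le4$ if $g=1$.
\end{proposition}

\begin{proof}
Suppose each $X_j$ has a continuous odd map to $\R^{n_j}\setminus\{0\}$. By Lemma~\ref{lem:semi}, $X_j$ is closed in the open set $\{\chi\le j\}$. Applying Tietze's theorem and taking the odd part, we extend the map to a nowhere vanishing odd map $\Phi_j$ on a symmetric open neighbourhood of $X_j$. Let $(\rho_j)$ be an even partition of unity subordinate to these neighbourhoods. Then $(\rho_j\Phi_j)_j$ is odd and has no zero on $\mathbb S$. The Borsuk--Ulam theorem gives
\[
\dim E\le\sum_jn_j\,.
\]
For $g\ge2$, Lemmas~\ref{lem:sign} and \ref{lem:circle} allow us to take $n_1=2$, and $n_j=1$ for the $2g-1$ other values of $j$.

For $g=1$, only $X_0$ and $X_1$ occur. If $u\in X_0$, the annulus $\Omega(u)$ determines a primitive class $\pm c\in H_1(M;\Z)$ along which $L$ has trivial holonomy. This class is locally constant on $X_0$, and is the same for $u$ and $-u$. Let $\nu$ be the intersection number with $c$. Then $(-1)^\nu$ is the only non-trivial $\pm1$-valued character which is trivial on $c$, so it is the holonomy of $L$. As $\nu(c)=0$, Lemma~\ref{lem:circle} applies to the open and closed subset of $X_0$ on which the class is $\pm c$. We may thus take $n_0=n_1=2$.
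\end{proof}

\section{Gluing along a line}\label{sec:glue}

From now on, $\omega=\ee^{\ii\pi/4}$.

\begin{definition}\label{def:block}
A \emph{block of degree $d$} is a Schr\"odinger operator on a real line bundle over a closed surface $S$, together with a conformal coordinate $\zeta$ centred at a point $p$ and a trivialization near $p$, such that:
\begin{itemize}
\item the potential vanishes near $p$;
\item the kernel has a basis $\psi_0,\dots,\psi_d$ with $\psi_0(p)=1$ and
\[
\psi_a=\Re(\omega\zeta^a)+O(|\zeta|^{a+1})\,,\qquad 1\le a\le d\,.
\]
\end{itemize}
\end{definition}

The goal of this section is the following result.

\begin{proposition}\label{prop:glue}
Let $S_1,\dots,S_n$ be blocks with degrees $d_j$ and indices $i_j$. Equip $S_1\#\cdots\#S_n$ with the line bundle obtained from the given trivializations. This bundle carries a Schr\"odinger operator of index $\sum_ji_j$ and nullity $1+\sum_jd_j$.
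\end{proposition}

\subsection{Multipoles on the real axis}
Let $x_j=3j$ for $1\le j\le n$, and let $B\subset\C$ be the unit disc. Consider the $m=1+\sum_jd_j$ functions
\[
v_0=1\,,\qquad v_{j,a}=\Re\big(\omega(z-x_j)^{-a}\big)\,,\quad 1\le a\le d_j\,.
\]
We index them by Greek letters. Each $v_\alpha$ equals $\Re(\omega r_\alpha)$ for a rational function $r_\alpha$ with real coefficients.

\begin{lemma}\label{lem:multipoles}
\begin{enumerate}[\rm (i)]
\item Let $r,\tilde r$ be rational functions with real coefficients and poles among the $x_j$. Put $v=\Re(\omega r)$ and $\tilde v=\Re(\omega\tilde r)$. Then for each $l$,
\[
\oint_{|z-x_l|=1}(v\,\partial_n\tilde v-\tilde v\,\partial_nv)\,\dd s=0\,.
\]
\item The products $v_\alpha v_\beta$, over unordered pairs $\{\alpha,\beta\}$, are linearly independent on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the Cauchy--Riemann equations and an integration by parts, the integral equals
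\[
\oint\Re(\omega r)\,\dd\Im(\omega\tilde r)+\Im(\omega r)\,\dd\Re(\omega\tilde r)=\Im\Big(\omega^2\oint r\tilde r'\,\dd z\Big)=-2\pi\Im\operatorname{Res}_{x_l}(r\tilde r')\,.
\]
The residue is real.

(ii) Suppose $\sum c_{\alpha\beta}v_\alpha v_\beta=0$ on $B$, with $c$ real and symmetric. The rational function
\[
\sum c_{\alpha\beta}\big(\omega r_\alpha(z)+\bar\omega r_\alpha(w)\big)\big(\omega r_\beta(z)+\bar\omega r_\beta(w)\big)
\]
vanishes for $w=\bar z\in B$, hence identically. Applying $\partial_z\partial_w$ gives $\sum c_{\alpha\beta}r'_\alpha(z)r'_\beta(w)=0$. The $r'_\alpha$ with $\alpha\neq0$ are linearly independent over $\C$, so $c_{\alpha\beta}=0$ for $\alpha,\beta\ne0$. What remains is a linear relation between the $v_\alpha$, which must be trivial.
\end{proof}

By (ii), there is a linear map $t\mapsto W_t\in C_c^\infty(B)$, defined on symmetric $m\times m$ matrices, such that
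\begin{equation}\label{e:Wt}
\int_BW_t\,v_\alpha v_\beta=t_{\alpha\beta}\,.
\end{equation}

\subsection{The glued surface}
We first prepare each block. Let $Q_j$ be its form, $V_j$ its potential and $\psi_{j,a}$ the basis of its kernel. Points have zero capacity, so $Q_j$ is negative definite on some $i_j$-dimensional space $N_j$ of sections vanishing near $p_j$. We may multiply $\zeta_j$ by a positive constant and rescale the $\psi_{j,a}$ accordingly. So we assume that the coordinate and the trivialization are defined on $\{|\zeta_j|\le4\}$, and that $V_j$ and the elements of $N_j$ vanish there.

Put $S_j^0=S_j\setminus\{|\zeta_j|<1\}$, and let $a_j(f)$ be the mean of $f$ over $\{|\zeta_j|=1\}$. Thus $a_j(\psi_{j,0})=1$.

\begin{lemma}\label{lem:Lambda}
There is a bounded linear map $\Lambda_j:L^2(S_j^0)\to\R^{i_j+d_j}$ with $\Lambda_j\psi_{j,0}=0$, and a constant $c>0$, such that
\begin{equation}\label{e:blockcoer}
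Q_j(f)\ge c\,\|f-a_j(f)\psi_{j,0}\|^2_{H^1(S_j)}\qquad\text{if } f\in H^1(S_j)\text{ and }\Lambda_jf=0\,.
\end{equation}
Moreover, $\Lambda_j$ is injective on $N_j\oplus\operatorname{span}(\psi_{j,1},\dots,\psi_{j,d_j})$.
\end{lemma}

\begin{proof}
For large $C$, the form $Q_j(f)+C\int_{S_j^0}f^2$ defines an equivalent scalar product on $H^1(S_j)$. For this scalar product, $\int_{S_j^0}f^2$ is represented by a compact operator $A$, and $Q_j$ by $1-CA$. The non-positive spectral subspace of $1-CA$ has dimension $i_j+d_j+1$. Choose an orthogonal eigenbasis of it containing $\psi_{j,0}$. These vectors have non-zero eigenvalues for $A$, so orthogonality to one of them is equivalent to orthogonality in $L^2(S_j^0)$. Let $\Lambda_j$ list the $L^2(S_j^0)$-products with the basis vectors other than $\psi_{j,0}$.

If $\Lambda_jf=0$, then $f=b\psi_{j,0}+f'$ with $Q_j(f)=Q_j(f')\ge c\|f'\|_{H^1}^2$. Since $a_j(f)-b=a_j(f')$, we obtain \eqref{e:blockcoer}. Suppose in addition that $f$ lies in the space named in the last claim. Then $Q_j(f)\ge0$ forces its $N_j$-component to vanish, and \eqref{e:blockcoer} gives $f\in\R\psi_{j,0}$. Hence $f=0$.
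\end{proof}

For small $\varepsilon>0$, remove the discs $\{|z-x_j|<\varepsilon\}$ from the Riemann sphere $\widehat\C$, and attach the $S_j^0$ through
\[
\zeta_j=\frac{\varepsilon}{z-x_j}\,.
\]
The result $M_\varepsilon$ is the connected sum of the $S_j$. It has a conformal structure, and a line bundle which is trivialized over the planar part. Define
\[
Q(f)=\int_{M_\varepsilon}|\dd f|^2+\sum_j\int_{S_j^0}V_jf^2\,,\qquad Q^t(f)=Q(f)+\int_BW_tf^2\,.
\]
Integrals and norms on $S_j^0$ always refer to the fixed metric of $S_j$. Constants below do not depend on $\varepsilon$ or $t$. We set $\ell=\log(1/\varepsilon)$ and
\[
N=\bigoplus_jN_j\,,\qquad Y=\Big\{f\in H^1(M_\varepsilon):\int_Bf=0,\ \ \Lambda_jf=0\text{ for all }j\Big\}.
\]

\begin{lemma}\label{lem:coer}
For $\varepsilon$ small and $f\in Y$,
\begin{equation}\label{e:coer}
\int_Bf^2+\frac1\ell\sum_j\|f\|^2_{H^1(S_j^0)}\le C\,Q(f)\,.
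\end{equation}
In particular, $Q$ is coercive on $Y$ for each small $\varepsilon$.
\end{lemma}

\begin{proof}
Let $f_j\in H^1(S_j)$ be equal to $f$ on $S_j^0$ and harmonic in $\{|\zeta_j|<1\}$. Write $a_j=a_j(f)$, and let $b_j$ be the mean of $f$ over $\{|z-x_j|=1\}$.

The annulus $\{\varepsilon<|z-x_j|<1\}$ is conformally a cylinder of length $\ell$. Expand $f$ in Fourier modes on it. The zero mode has energy at least $2\pi(a_j-b_j)^2/\ell$. The mode $q\neq0$ has energy at least $\tanh(|q|\ell)$ times that of the corresponding mode of $f_j$ in $\{|\zeta_j|<1\}$, and $\tanh(|q|\ell)\ge1-2\varepsilon^2$. With $P=\widehat\C\setminus\bigcup_j\{|z-x_j|<1\}$, we get
\[
Q(f)\ge\mathcal E-2\varepsilon^2\sum_j\|f_j\|^2_{H^1}\,,\qquad
\mathcal E:=\int_P|\dd f|^2+\sum_j\Big(Q_j(f_j)+\frac{2\pi}{\ell}(a_j-b_j)^2\Big).
\]
All terms of $\mathcal E$ are non-negative by \eqref{e:blockcoer}. The Poincar\'e and trace inequalities on the fixed domain $P$ give $\int_Bf^2+\sum_jb_j^2\le C\mathcal E$. Hence $a_j^2\le C\ell\mathcal E$, and \eqref{e:blockcoer} yields $\|f_j\|^2_{H^1}\le C\ell\mathcal E$. Since $\varepsilon^2\ell\to0$, we have $Q(f)\ge\mathcal E/2$ for small $\varepsilon$, which proves \eqref{e:coer}.

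Coercivity follows because $Q(f)+C\sum_j\int_{S_j^0}f^2$ is coercive on $H^1(M_\varepsilon)$ for large $C$.
\end{proof}

\subsection{Approximate zero modes}

\begin{lemma}\label{lem:quasi}
There are smooth sections $u_\alpha$ on $M_\varepsilon$ with the following properties as $\varepsilon\to0$.
\begin{enumerate}[\rm (i)]
\item $u_\alpha\to v_\alpha$ uniformly on $B$.
\item $|Q(u_\alpha,f)|\le C\varepsilon\sum_l\|f\|_{L^2(S_l^0)}$ for all $f$, and $Q(u_\alpha,f)=0$ for $f\in N$.
\item $Q(u_\alpha,u_\beta)\to0$.
\item For small $\varepsilon$, the $u_\alpha$ form a basis of a space $Z$ such that $H^1(M_\varepsilon)=Z\oplus N\oplus Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth function $\kappa_l$ on $S_l$, equal to $1$ on $\{|\zeta_l|\le2\}$ and supported in $\{|\zeta_l|<3\}$. We also regard it as a section over $S_l$, and as a function on $M_\varepsilon$ equal to $1$ outside $S_l^0$.

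A section $f$ over $S_j$ is defined on $S_j^0$ and, through $\zeta_j$, on all of $\{z\in\widehat\C:|z-x_j|\ge\varepsilon\}$. For $l\neq j$, this set contains the annulus $\{\varepsilon/4\le|z-x_l|\le\varepsilon\}$, which is the collar $\{1\le|\zeta_l|\le4\}$ of $S_l^0$. So $[f]_j:=f\prod_{l\ne j}\kappa_l$ is a well-defined section over $M_\varepsilon$.

Put $h_{j,a}=\varepsilon^{-a}\psi_{j,a}$. On $\{|z-x_j|\ge\frac12\}$, the functions $h_{j,a}$ and $\psi_{j,0}$ are harmonic, and Definition~\ref{def:block} gives
\begin{equation}\label{e:tails}
h_{j,a}=v_{j,a}+O(\varepsilon)\,,\qquad\psi_{j,0}=1+O(\varepsilon)\,.
\end{equation}
We define
\[
e_l=[\psi_{l,0}-\kappa_l]_l\,,\qquad u_0=\prod_l\kappa_l+\sum_le_l\,,\qquad u_{j,a}=[h_{j,a}]_j+\sum_{l\ne j}h_{j,a}(x_l)\,e_l\,.
\]
These sections are harmonic outside the $S_l^0$, and (i) follows from \eqref{e:tails}.

On $S_l^0\cup\{\varepsilon\le|z-x_l|<2\}$, we can write
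\begin{equation}\label{e:split}
u_\alpha=k_{\alpha,l}+\kappa_l\,g_{\alpha,l}\,,
\end{equation}
where $k_{\alpha,l}\in\ker Q_l$ and $g_{\alpha,l}$ is harmonic on the full disc $\{|z-x_l|<2\}$. Explicitly,
\[
(k_{\alpha,l},\,g_{\alpha,l})=
\begin{cases}
\big(\psi_{l,0},\ O(\varepsilon)\big)&\text{if }\alpha=0,\\
\big(h_{l,a},\ O(\varepsilon)\big)&\text{if }\alpha=(l,a),\\
\big(h_{j,a}(x_l)\psi_{l,0},\ h_{j,a}-h_{j,a}(x_l)+O(\varepsilon)\big)&\text{if }\alpha=(j,a),\ j\neq l.
\end{cases}
\]
Each $O(\varepsilon)$ stands for a combination of the $\psi_{l',0}-1$, $l'\ne l$, with bounded coefficients. In all cases $g_{\alpha,l}$ is uniformly bounded and $g_{\alpha,l}(x_l)=O(\varepsilon)$. Therefore $\kappa_lg_{\alpha,l}=O(\varepsilon)$ in $C^2(S_l^0)$. By \eqref{e:split},
\begin{equation}\label{e:residual}
Q(u_\alpha,f)=-\sum_l\int_{2\le|\zeta_l|\le3}f\,\Delta(\kappa_lg_{\alpha,l})\,,
\end{equation}
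and (ii) follows.

Now take $f=u_\beta$ in \eqref{e:residual}. The part $\kappa_lg_{\beta,l}$ contributes $O(\varepsilon^2)$. For the part $k_{\beta,l}$, we apply Green's formula on $\{\varepsilon/4\le|z-x_l|\le1\}$, where $k_{\beta,l}$ is harmonic. This gives
\[
Q(u_\alpha,u_\beta)=-\sum_l\oint_{|z-x_l|=1}\big(k_{\beta,l}\,\partial_ng_{\alpha,l}-g_{\alpha,l}\,\partial_nk_{\beta,l}\big)\,\dd s+O(\varepsilon^2)\,.
\]
By \eqref{e:tails}, near these circles the harmonic functions $k_{\beta,l}$ and $g_{\alpha,l}$ converge to real linear combinations of the $v_\gamma$. So (iii) follows from Lemma~\ref{lem:multipoles}~(i).

For (iv), suppose $\sum_\alpha c_\alpha u_\alpha+\sum_lf_l\in Y$ with $f_l\in N_l$. Apply $\Lambda_l$ and use \eqref{e:split}. As $\Lambda_l\psi_{l,0}=0$, we find
\[
\Lambda_l\Big(f_l+\sum_{a=1}^{d_l}c_{l,a}\varepsilon^{-a}\psi_{l,a}\Big)=O(\varepsilon|c|)\,.
\]
By Lemma~\ref{lem:Lambda}, all $c_{l,a}$ and $f_l$ are $O(\varepsilon|c|)$. The condition on the integral over $B$, together with (i), then gives $c_0=O(\varepsilon|c|)$. So $c=0$ and $f_l=0$ when $\varepsilon$ is small. Since $Y$ has codimension at most $m+\dim N$, this proves (iv).
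\end{proof}

\subsection{From approximate to exact zero modes}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
By \eqref{e:coer}, there is $t_0>0$ such that $Q^t\ge\frac12Q$ on $Y$ for $|t|\le t_0$ and all small $\varepsilon$. On $N$, the form $Q^t=Q$ is negative definite. Hence $Q^t$ is invertible on $X=N\oplus Y$, with index $\dim N=\sum_ji_j$. Let $\cM_\varepsilon(t)$ be the reduced form on $Z$, as in \S\ref{sec:reduction}. It is continuous in $t$, and is given by the saddle value
\[
\cM_\varepsilon(t)(u)=\min_{y\in Y}\max_{f\in N}Q^t(u+f+y)\,.
\]

Let $u=\sum c_\alpha u_\alpha$. Taking $y=0$ and using $Q^t(u,N)=0$, we see that $\cM_\varepsilon(t)(u)\le Q^t(u)$. On the other hand, Lemmas~\ref{lem:coer} and \ref{lem:quasi} give
\[
|Q^t(u,y)|\le C\big(\varepsilon\sqrt\ell+|t|\big)\,|c|\,Q^t(y)^{1/2}\qquad\text{for } y\in Y\,.
\]
Taking $f=0$, we deduce that $\cM_\varepsilon(t)(u)\ge Q^t(u)-C(\varepsilon^2\ell+|t|^2)|c|^2$.

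Finally, $Q^t(u_\alpha,u_\beta)\to t_{\alpha\beta}$ by \eqref{e:Wt} and Lemma~\ref{lem:quasi} (i), (iii). So in the basis $(u_\alpha)$,
\[
|\cM_\varepsilon(t)-t|\le C|t|^2+o(1)\qquad\text{as }\varepsilon\to0\,,
\]
uniformly for $|t|\le t_0$. Choose $0<r\le t_0$ with $Cr\le\frac12$, and then $\varepsilon$ so small that the last term is at most $r/2$. By Brouwer's theorem, $\cM_\varepsilon(t)=0$ for some $|t|\le r$. By \eqref{e:schur}, this $Q^t$ has index $\sum_ji_j$ and nullity $m$.
\end{proof}

\section{Construction of blocks}\label{sec:blocks}

We obtain blocks from operators with a larger kernel, by pushing about half of the kernel to positive energies.

Consider a Schr\"odinger operator on a line bundle over a closed surface $S$, with form $Q$ and kernel $E$. Let $D=\{|\zeta|\le r_0\}$ be a conformal disc on which $V\dd A$ has a radial density $q(|\zeta|)$ with respect to Lebesgue measure. We take $r_0$ so small that $\sup|q|$ is less than the first Dirichlet eigenvalue of the Euclidean disc $D$. For a section $f$, let $\hat f(n)$ be its Fourier coefficients on $\partial D$. We make two assumptions.

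\smallskip

\noindent\textbf{(F)} The map $E\ni f\mapsto(\hat f(0),\dots,\hat f(d-1))\in\R\times\C^{d-1}$ is surjective but not injective, and the map $E\ni f\mapsto(\hat f(0),\dots,\hat f(d))$ is injective.

\smallskip

\noindent\textbf{(T)} Let $(f_i)$ be a basis of $E$ and $c$ a real symmetric matrix. If $\sum c_{ij}f_if_j$ and the trace-free part of $\sum c_{ij}\,\dd f_i\otimes\dd f_j$ both vanish on $S\setminus D$, then $c=0$.

\smallskip

Condition \textbf{(T)} is Arnold's transversality hypothesis \cite{CdV88} for variations of the potential and of the conformal class.

\begin{proposition}\label{prop:blocks}
Under \textbf{\upshape(F)} and \textbf{\upshape(T)}, the same line bundle carries a block of degree $d$ and index $\ind Q$.
\end{proposition}

\begin{proof}
Varying $V\dd A$ and the conformal class changes $Q$, to first order, by
\[
\int\big(Wf^2+\langle h,\dd f\otimes\dd f\rangle\big)\,\dd A\,,
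\]
where $W$ is any function and $h$ any trace-free symmetric tensor. By \textbf{(T)} and duality, the variations supported in $S\setminus D$ produce all of $\Sym(E)$ upon restriction to $E$. So there is a smooth family of Schr\"odinger forms $Q_s$, for $s$ near $0$ in $\Sym(E)$, whose data are unchanged on $D$, such that $Q_0=Q$ and $Q_s|_E=s+O(|s|^2)$.

Next, multiply $q$ by a smooth radial cutoff with values in $[0,1]$, equal to $0$ for $|\zeta|\le\delta$ and to $1$ for $|\zeta|\ge2\delta$, obtained by scaling a fixed profile. Call the resulting form $Q_{s,\delta}$, and let $Q_{s,0}=Q_s$. As $H^1$ embeds in $L^4$, these forms are norm-continuous in $(s,\delta)$, including at $\delta=0$.

We apply \S\ref{sec:reduction} with $Z=E$ and a fixed complement $X$. For small $(s,\delta)$, the form $Q_{s,\delta}|_X$ is invertible and has index $\ind Q$. The map $R_{s,\delta}$ and the reduced form $\cM(s,\delta)$ are continuous in $(s,\delta)$, with $R_{0,0}=\mathrm{Id}$ and $\cM(s,0)=s+O(|s|^2)$.

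Condition \textbf{(F)} is open, so it holds for $R_{s,\delta}E$. We may therefore make the following choices in this space, continuously for small $(s,\delta)$. First choose $\psi_d\ne0$ with $\hat\psi_d(n)=0$ for $0\le n<d$. Then $\hat\psi_d(d)\neq0$, so after normalization $\hat\psi_d(d)=\omega\ee^{\ii d\varphi}$ for some angle $\varphi$. Then choose $\psi_0$ with $\hat\psi_0(0)=1$, and for $1\le a<d$ choose $\psi_a$ with
\[
\hat\psi_a(n)=0\quad(0\le n<a)\,,\qquad\hat\psi_a(a)=\omega\ee^{\ii a\varphi}\,.
\]
Write $\operatorname{span}(\psi_0,\dots,\psi_d)=R_{s,\delta}F_{s,\delta}$ with $F_{s,\delta}\subset E$. Let $\Pi(s,\delta)\in\Sym(E)$ be the squared distance to $F_{s,\delta}$, for a fixed Euclidean norm on $E$.

Fix a small $r>0$, and then take $\delta,\eta>0$ small enough. By Brouwer's theorem, there is $|s|\le r$ with
\[
\cM(s,\delta)=\eta\,\Pi(s,\delta)\,.
\]
By \eqref{e:schur}, $Q_{s,\delta}$ has index $\ind Q$ and kernel $\operatorname{span}(\psi_0,\dots,\psi_d)$.

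It remains to look at the centre of $D$. The equation separates in polar coordinates on $D$. For $n\ge0$, the radial factor of the regular solution with angular mode $n$ equals $|\zeta|^n$ near $0$. It has no zero in $(0,r_0]$, since such a zero would give a Dirichlet zero mode on a subdisc of $D$, contrary to the choice of $r_0$. So there are constants $c_n>0$ such that near $0$,
\[
\psi_a=c_0\hat\psi_a(0)+\Re\sum_{n\ge1}c_n\hat\psi_a(n)\zeta^n\,.
\]
In the coordinate $\ee^{\ii\varphi}\zeta$, suitable multiples of the $\psi_a$ satisfy Definition~\ref{def:block}.
\end{proof}

\section{Examples and end of the proofs}\label{sec:examples}

\subsection{Flat tori}
Consider $-\Delta-\lambda$ on a flat torus, possibly twisted by a real line bundle. Suppose that its complexified kernel is spanned by $\ee^{\pm\ii\xi_1\cdot x},\dots,\ee^{\pm\ii\xi_d\cdot x}$, where $d\le3$, $|\xi_j|^2=\lambda>0$, and the $\xi_j$ are pairwise non-parallel. Let $D$ be a small disc about $0$.

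If $f=\sum_\xi b_\xi\ee^{\ii\xi\cdot x}$, then
\[
\hat f(n)=\ii^nJ_n(\sqrt\lambda\,r_0)\sum_\xi b_\xi\,\ee^{-\ii n\arg\xi}\,,
\]
and the Bessel factors are non-zero for small $r_0$. The $2d$ arguments are distinct. By the Vandermonde determinant, any $2d$ consecutive Fourier coefficients give an isomorphism $E\otimes\C\to\C^{2d}$. This implies \textbf{(F)}.

A non-zero sum of two vectors on a circle centred at $0$ determines the unordered pair. So the only quadratic relations in $E$ are
\[
\sum_jc_j\big(\cos^2(\xi_j\cdot x)+\sin^2(\xi_j\cdot x)\big)=0\,,\qquad\text{with }\sum_jc_j=0\,.
\]
By analyticity, the same is true on $S\setminus D$. The corresponding tensor in \textbf{(T)} is $\sum_jc_j\,\xi_j\otimes\xi_j$, which is trace-free. The squares of at most three pairwise non-parallel vectors are linearly independent, so this tensor vanishes only if $c=0$. This is \textbf{(T)}.

Proposition~\ref{prop:blocks} now gives two blocks.
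\begin{enumerate}[\rm (a)]
\item On $\R^2/2\pi\Z^2$, take the bundle whose sections are antiperiodic in both variables. The lowest eigenvalue is $\frac12$, with the four frequencies $(\pm\frac12,\pm\frac12)$. We obtain a \emph{twisted torus of degree $2$ and index $0$}.
\item On the equilateral torus with the trivial bundle, the first positive eigenvalue has six frequencies. We obtain a \emph{torus of degree $3$ and index $1$}.
\end{enumerate}

\subsection{The sphere and the projective plane}
Let $\mathcal H_d$ be the space of spherical harmonics of degree $d$, and let $D$ be a small cap about a pole. The standard basis of $\mathcal H_d\otimes\C$ has one element in each angular mode $|n|\le d$, so \textbf{(F)} holds.

The six quadratic monomials in the coordinates are linearly independent on the sphere, so \textbf{(T)} holds for $d=1$. For $d=2$, multiplication maps the symmetric square of $\mathcal H_2$ equivariantly to $\mathcal H_0\oplus\mathcal H_2\oplus\mathcal H_4$. Both spaces have dimension $15$. The map is onto, because the Legendre polynomials satisfy $P_2^2=\frac15P_0+\frac27P_2+\frac{18}{35}P_4$. So it is injective, and \textbf{(T)} follows by analyticity. We get two more blocks, both with the trivial bundle.
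\begin{enumerate}[\rm (a)]
\setcounter{enumi}{2}
\item From $-\Delta-2$ on the round sphere, a \emph{sphere of degree $1$ and index $1$}.
\item From $-\Delta-6$ on the round $\R P^2$, a \emph{projective plane of degree $2$ and index $1$}.
\end{enumerate}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{th:higher}]
In each case we apply Proposition~\ref{prop:glue}.

(i) Let $g$ be the genus. Glue $g$ blocks of type (a) and $k$ blocks of type (c). The index is $k$, the nullity is $1+2g+k$, and the bundle is non-trivial. The diffeomorphisms of $M$ act transitively on the non-zero elements of $H^1(M;\Z/2)$, since they induce all of $\mathrm{Sp}(2g,\Z/2)$. So every non-trivial $L$ is obtained.

(ii) Glue $g$ blocks of type (b) and $k-g$ blocks of type (c). The index is $k$ and the nullity is $1+3g+(k-g)=k+2g+1$.

(iii) Write $h=2a+b$ with $b\in\{1,2\}$. The condition $k>h/2$ means that $k\ge a+b$. Glue $a$ blocks of type (b), $b$ blocks of type (d) and $k-a-b$ blocks of type (c). The resulting surface is $M$, the index is $k$, and the nullity is $1+3a+2b+(k-a-b)=k+h+1$.
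\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ground}]
The upper bounds are Proposition~\ref{prop:upper}. For $g\ge2$, Theorem~\ref{th:higher}~(i) with $k=0$ gives a non-negative operator whose kernel has dimension $2g+1$. For $g=1$, the flat operator in example (a) has a ground state of multiplicity $4$, and all non-trivial bundles are again equivalent under diffeomorphisms.
\end{proof}

\end{document}
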